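\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tb}{\mathrm{tb}}
\newcommand{\Leg}{\mathrm{Leg}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\mv}[2]{\langle #1|#2\rangle}

\begin{document}

\title{A Classification of Twisted Legendrian Arborescent Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all Legendrian and transverse representatives, in the standard contact $3$-sphere, of the arborescent links whose trees have weight at least $d+2$ in absolute value at each vertex of valence $d\geq3$. The tree, the signs of the weights and the Thurston--Bennequin invariant are arbitrary. The representatives correspond to systems of walks in the Farey tessellation modulo six types of local moves. The main geometric step shows that the circles around the twisted bands can be realized with $\tb=-1$ in exactly one way.
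\end{abstract}
\maketitle

\section{Introduction}

To classify the Legendrian representatives of a link type, one has to produce a complete list and then decide which of its members are isotopic. Convex surface theory often accomplishes the first task. The second is usually left to contact homology or knot Floer homology, and these invariants do not always suffice.

Both tasks were carried out for torus knots and the figure-eight knot by Etnyre and Honda \cite{EH}, and for twist knots by Etnyre, Ng and V\'ertesi \cite{ENV}. For the next family, the double twist knots $K(4,m)$, F\"oldv\'ari and V\'ertesi \cite{FV} bounded the number of representatives with maximal $\tb$ from above. Lower bounds for some two-bridge knots appear in \cite{F}, and Traynor \cite{Tr} and Schneider \cite{Sc} studied which flypes of Legendrian rational tangles are isotopies. Dynnikov and Prasolov \cite{DP} gave an algorithm that compares any two given Legendrian links, but it does not describe the answer for infinite families.

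Here we carry out both tasks for a large class of arborescent links. Let $T$ be a finite plane tree with at least one edge. Give each vertex $v$ an integer weight $w_v$, and write $d_v$ for its valence. Plumb unknotted bands with $w_v$ half twists according to $T$. The boundary of the resulting surface is the \emph{arborescent link} $K_T$. Our sign convention is that a single band of positive weight bounds a positive torus link. Bonahon and Siebenmann \cite{BS} classified these links smoothly, in terms of weighted trees modulo local moves. We prove a Legendrian counterpart of their theorem.

Call $v$ \emph{heavy} if
$$|w_v|\geq\max(4,d_v+2).$$
Call $T$ \emph{twisted} if every vertex of valence at least three is heavy and $|w_v|\geq2$ for all $v$. The second condition is part of the normal form of \cite{BS}. Twisted trees can have any shape and any signs. They give all nontrivial, nonsplit two-bridge links, as well as alternating and non-alternating links with arbitrarily many essential Conway spheres.

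It is convenient to fix a link $K\subset S^3$ and vary the contact structure. Let $\Leg(K)$ be the set of positive, cooriented, tight contact structures on $S^3$ for which $K$ is Legendrian, up to isotopy through such structures. We call its elements \emph{marked representatives}. By \cite{El}, the Legendrian isotopy classes of type $K$ in $(S^3,\xi_{\mathrm{std}})$ are the orbits in $\Leg(K)$ of the smooth symmetry group $\pi_0\mathrm{Diff}^+(S^3,K)$.

A \emph{decoration} of $T$ consists of walks in the Farey tessellation, with a binary choice at each step and a linear condition at each branch vertex; see Definition \ref{def:decoration}.

\begin{theorem}\label{thm:main}
If $T$ is twisted, then $\Leg(K_T)$ is in bijection with the set of decorations of $T$ modulo the moves \textup{(R1)--(R4), (C)} and \textup{(T)} of Definition \ref{def:moves}.
\end{theorem}

Each move involves at most four consecutive steps of a walk, and the list depends neither on $T$ nor on $\tb$. Stabilization inserts a word of three steps, which we call a \emph{loop}. This leads to the transverse classification.

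\begin{corollary}\label{cor:transverse}
Let $T$ be twisted. A representative of $K_T$ destabilizes if and only if its decoration is equivalent to one containing a loop. For a fixed orientation of $K_T$, the transverse isotopy classes correspond to the decorations modulo the moves, the deletion of loops that are negative stabilizations, and the symmetries of the oriented link.
\end{corollary}

The moves are simple enough to give exact counts. We record the following consequences.

\begin{corollary}\label{cor:product}
If every vertex of $T$ is heavy and has positive weight, then the number of marked representatives of $K_T$ with maximal $\tb$ is
$$2\prod_{v}\binom{w_v+1}{d_v-1}.$$
\end{corollary}

The knot $K(4,m)$ of \cite{FV} comes from the tree with two vertices, of weights $-4$ and $m$.

\begin{corollary}\label{cor:double}
For $|m|\geq4$, the number of marked representatives of $K(4,m)$ with maximal $\tb$ is
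$$
\begin{cases}
4, & \text{if } m>0,\\
m^2+4, & \text{if } m<0 \text{ is even},\\
\frac12(|m|-1)(|m|+9), & \text{if } m<0 \text{ is odd}.
\end{cases}
$$
\end{corollary}

For $K(4,-4)=7_4$ this number is $20$. It is consistent with the five oriented representatives and the symmetry group $\mathbb{Z}/4$ of this oriented knot \cite{CN,PS}.

The arguments of \cite{ENV} and \cite{FV} begin by realizing an unknot around a twist region with $\tb=-1$. We borrow this idea and add a uniqueness statement, which takes the place of the Floer-theoretic invariants. Let $U_v$ be a small circle around the band of $v$.

\begin{theorem}\label{thm:circles}
Let $T$ be twisted, let $R$ be a set of heavy vertices containing all vertices of valence at least three, and put $\U=\bigcup_{v\in R}U_v$. Forgetting $\U$ is a bijection from the elements of $\Leg(K_T\cup\U)$ with $\tb(U_v)=-1$ for all $v\in R$ onto $\Leg(K_T)$.
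\end{theorem}

To prove this, we start with arbitrary Legendrian circles and cut along twice-punctured disks that they bound. The pieces are thickened four-punctured spheres. Heaviness forces a long walk in the Farey tessellation, which passes through spheres that carry better circles. A local change of the decomposition cannot destroy all of these spheres, and it follows that all ways of improving the circles have the same outcome. Heaviness is needed for this estimate, and trees with a light branch vertex remain outside our results.

In Section \ref{sec:prelim} we recall the tools and define the decorations. All proofs are in Section \ref{sec:classification}.

\section{Preliminaries}\label{sec:prelim}

We use Giroux flexibility, Legendrian realization, edge rounding and bypasses as in \cite{Gi,H1}. A \emph{structure} on a $3$-manifold containing a link or tangle $K$ is a positive, cooriented, tight contact structure for which $K$ is Legendrian. Structures are considered up to isotopy relative to a convex boundary. There is a unique tight contact structure on $S^3$, and on a ball with a given convex boundary whose dividing set is connected \cite{El}. Gluing tight manifolds along convex spheres preserves tightness \cite{Co}.

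A surface transverse to $K$ will always meet a standard neighborhood of $K$ in disks bounded by meridional ruling curves. We collapse these disks to \emph{punctures}. On a convex surface the punctures then lie on the dividing set, which we orient as a positive transversal. Bypasses are attached away from the punctures, and a \emph{layer} is the region swept out by one bypass attachment.

\begin{theorem}[Isotopy Discretization, \cite{Co,H2}]\label{thm:discrete}
Suppose that two convex surfaces with the same Legendrian boundary are isotopic relative to the boundary. Then they are joined by a finite sequence of convex surfaces in which consecutive members differ by one bypass attachment.
\end{theorem}

We apply this to surfaces bounded by ruling curves on standard tori. Translation along such a torus extends to a contact isotopy, so isotopies that slide the boundary are covered as well.

\begin{theorem}[B.~Tian \cite{Ti}; see {\cite[Section 2.2]{HT}}]\label{thm:tian}
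Let $\Sigma$ be a compact oriented surface. A contact structure on $\Sigma\times[0,1]$ with convex boundary and vertical dividing set on $\partial\Sigma\times[0,1]$ is a product of layers. Any two such decompositions are related by isotopy, by inserting or deleting trivial bypasses, and by exchanging consecutive bypasses with disjoint attaching arcs.
\end{theorem}

Let $P$ be a sphere with four punctures. A \emph{slab} is $P\times[0,1]$ with its four vertical strands. To apply Theorem \ref{thm:tian} to a slab, remove standard neighborhoods of the strands and straighten the dividing curves on the four tubes. This only rotates the dividing set at one end around the punctures, so its isotopy class in $P$ is unchanged.

We now describe the smooth decomposition of $K=K_T$. For each vertex $v$, take a copy of $S^3$ containing the band of $v$ and the circle $U_v$, and remove a small ball around each of the $d_v$ plumbing squares. Gluing these pieces along the edges of $T$ gives $(S^3,K)$. On the sphere of an edge $uv$, the \emph{slopes at $v$} are normalized as follows. Curves parallel to $U_v$ have slope $\infty$. Curves parallel to $U_u$, which separate the two sides of the band of $v$, have slope $0$. If the ball is enlarged to swallow $k$ positive half twists of that band, the curve separating the two sides has slope $k$. Consequently:
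\begin{itemize}
\item slope $x$ at $u$ is slope $1/x$ at $v$;
\item a piece of valence two is a slab, which identifies slope $x$ at one end with slope $w_v-x$ at the other;
\item a piece of valence one is a ball with a trivial tangle, whose strands are separated by a compressing disk of slope $w_v$.
\end{itemize}

Fix $R$ as in Theorem \ref{thm:circles}, and call its elements \emph{rings}. Theorem \ref{thm:main} holds for every such choice. Vertices of valence one outside $R$ are \emph{caps}. The rings and caps divide $T$ into paths, called \emph{legs}, and each leg determines a slab.

\begin{definition}
A \emph{state} is an isotopy class of oriented simple closed curves on $P$ passing through all four punctures. If $b$ directly follows $a$ on a state, the \emph{letter} $\mv ab$ is the bypass whose attaching arc starts just before $a$, crosses the curve between $a$ and $b$, ends just after $b$, and keeps the curve connected. A \emph{word} is a sequence of letters, applied from left to right to an initial state.
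\end{definition}

Opposite arcs of a state have the same slope, and the two slopes span an edge of the Farey tessellation. Each edge carries two states, which differ by orientation. The letter $\mv ab$ applies a half twist along the arc $ab$. It exchanges $a$ and $b$ in the cyclic order, keeps the slope of $ab$, and moves to another side of a Farey triangle. All these half twists have the same handedness, so the letters run around each triangle in a fixed direction. A word thus projects to a directed \emph{walk} on Farey edges, and each step of a walk is realized by two letters. Every walk is obtained from the unique shortest walk with the same ends by inserting circuits around triangles.

A slab can be read from either end; read backwards, $\mv ab$ becomes $\mv ba$. When we read toward a ring, a letter that keeps $\infty$ adds a crossing of a front \cite[Section 3]{EV}. This is a positive half twist, so it takes $\{\infty,k\}$ to $\{\infty,k+1\}$.

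For consecutive blocks $A,B$ of punctures, let $\mv AB$ be the word of $|A||B|$ letters that carries $A$ forward past $B$. It is well defined up to the move (R1) below. For the cyclic order $a,b,c,d$, the words $\mv a{bcd}$ and $\mv{bcd}a$ return to the initial state. We call them the \emph{forward} and \emph{backward loops} at $a$. They are the two stabilizations of the strand $a$; compare \cite[Section 3]{EV}.

\begin{definition}\label{def:decoration}
A \emph{decoration} of $T$ assigns a word to each leg, subject to the following conditions on the end states.
\begin{itemize}
\item The state at a cap contains the compressing slope.
\item The states at a ring $v$ have slopes $\{\infty,k_1\},\dots,\{\infty,k_{d_v}\}$, where
$$k_1+\dots+k_{d_v}=t_v:=w_v+2-d_v.$$
\item Neighboring states at a ring order the two strands between them in the same way. Here each state orders the strands by the orientation of the arc of slope $\infty$ that joins them.
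\end{itemize}
\end{definition}

\begin{definition}\label{def:moves}
The \emph{moves} are the following replacements and their inverses. In the first five, the initial cyclic order is $a,b,c,d$.
\begin{itemize}
\item[(R1)] $\mv ab\mv cd=\mv cd\mv ab$.
\item[(R2)] $\mv a{bc}\mv bc=\mv bc\mv a{cb}$.
\item[(R3)] The forward and backward loops at any puncture commute with every letter.
\item[(R4)] $\mv b{cd}\mv d{ba}=\mv d{ab}\mv b{dc}$ and $\mv{cd}a\mv{ba}c=\mv{ab}c\mv{dc}a$.
\item[(C)] Read a leg away from a cap, and suppose that the arcs $ab$ and $cd$ have the compressing slope. Delete an initial subword $\mv b{cd}$ or $\mv{cd}a$.
\item[(T)] Read a leg at a ring, and the next leg in the cyclic order, toward that ring. Let $p,q$ be the strands between them, and let $*$ stand for the other two punctures on either sphere. Delete a word of the upper row below from the end of the first leg, and append the word beneath it to the second leg.
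$$
\begin{array}{c|c|c|c}
X&S&Z&\text{loop}\\\hline
\mv pq&\mv q*&\mv *p&\text{a loop at $p$ or $q$}\\
\mv qp&\mv *q&\mv p*&\text{the opposite loop at the same strand}
\end{array}
$$
If the ring has valence one, the two legs coincide.
\end{itemize}
\end{definition}

The columns $X,S,Z$ correspond to the building blocks of Legendrian $2$-braids found by Etnyre and V\'ertesi \cite{EV}.

\section{The classification}\label{sec:classification}

We treat the slabs in Subsection \ref{sub:slab} and the caps in Subsection \ref{sub:cap}. Subsections \ref{sub:disks} and \ref{sub:reduce} deal with the rings and complete the proofs of the theorems. The counts are made in Subsection \ref{sub:count}.

\subsection{Between two spheres}\label{sub:slab}

\begin{proposition}\label{prop:slab}
The structures on a slab with given end states correspond bijectively to the words between these states modulo \textup{(R1)--(R4)}.
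\end{proposition}

\begin{proof}
By tightness, every convex level sphere has a connected dividing curve. Its two sides are disks, so an attaching arc $\delta$ is determined by the three points where it meets the curve, together with the sides on which its two halves lie. For one of the two cyclic orders of these points, the bypass disconnects the curve and cannot occur. In the other case, number the points $p_1,p_2,p_3$ along the oriented curve, with $p_2$ the middle point of $\delta$. The chord $p_1p_2$ then always lies on the same side of the curve, and $p_2p_3$ lies on the opposite side.

Write $J=(p_1,p_2)$, $I=(p_2,p_3)$ and $H=(p_3,p_1)$, and use the same names for the blocks of punctures in these intervals. After the attachment, the curve runs through the intervals in the order $I,J,H$, and it is the end state of $\mv JI$. We assign this word to $\delta$. It is empty exactly when the bypass is trivial.

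Next we compare the two orders of attaching disjoint arcs $\delta,\delta'$, using primes for the data of $\delta'$. Chords on the same side do not cross, so
$$p_1'\in J\iff p_2'\in J,\qquad p_2'\in I\iff p_3'\in I.$$
If $p'_1,p'_2,p'_3$ lie in three different intervals, these are $I,H,J$, respectively. Then $\delta$ reverses their cyclic order, and attaching both bypasses contradicts tightness. Two cases remain.

\emph{Case 1: the points of $\delta'$ lie in exactly two intervals.} Up to reflection, they lie in $J,J,H$ or in $I,H,H$. For suitable consecutive blocks $A,B,C,D,E$, possibly empty, the two orders give the two sides of
\begin{align}
\mv{ABC}D\mv B{CE}&=\mv B{CDE}\mv{AC}D,\label{eq:split}\\
\mv A{BC}\mv{CAD}E&=\mv{CD}E\mv A{BEC},\notag
\end{align}
respectively. Lift the punctures to the universal cover of the circle. In each line, the two words give the same periodic permutation, and neither exchanges a pair of lifted punctures twice. They are therefore reduced words for one element of the affine symmetric group. By Matsumoto's theorem \cite{Ma}, such words are related by commutation and braid relations, that is, by (R1) and (R2).

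\emph{Case 2: the points of each arc lie in a single interval of the other.} If one of these two intervals is $H$ or $H'$, then either the bypasses move disjoint blocks, or one rearranges a block that the other moves as a whole. If the intervals are $I$ and $J'$, then $J$ moves forward and $I'$ moves backward. In either order, a lift of $J$ crosses two different lifts of $I'$, once each. The intervals $J$ and $I'$ are symmetric to this. In all these situations Matsumoto's theorem applies again.

Up to reflection, the last possibility is that the intervals are $I$ and $I'$. The circle then reads $J,A,H',J',B,H$ for some blocks $A,B$. If $J$ or $J'$ has no punctures, the two words agree. Suppose that both have punctures. If $J\cup H$ or $J'\cup H'$ has only one puncture, then one bypass is a loop, and (R3) applies. Otherwise these two unions are complementary pairs. Each bypass then moves one or both punctures of its pair forward past the other pair, and the two orders are related by repeated use of (R4).

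By Theorem \ref{thm:tian}, we obtain a well-defined map from structures to words modulo the relations.

Conversely, every letter is a trivial bypass on the unpunctured sphere, so every word defines a tight structure. Relations (R1), (R2) and (R4) hold for these structures because they are instances of Case 2. Formula \eqref{eq:split} also holds for layers. Taking $C$ and $E$ without punctures, we see that the layer assigned $\mv{AB}D$ is the product of those assigned $\mv BD$ and $\mv AD$. With the reflected statement, this shows that every layer is the product of the letters of its word. Finally, (R3) holds because the attaching arc of a loop can be drawn arbitrarily close to its puncture. The two maps are mutually inverse.
\end{proof}

Inspecting the possible sizes of $J$ and $I$ also shows that \emph{the two end states of any layer have a slope in common}.

There are three involutions of $P$ that permute the punctures freely and preserve every slope. Represent each Farey edge by a curve through the punctures that is invariant under them. We can then measure the total twisting of the four strands of a word against the product framing.

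\begin{lemma}\label{lem:twisting}
The total twisting of a word depends only on its walk. It drops by one when a circuit around a triangle is inserted.
\end{lemma}

\begin{proof}
The letters over one step of a walk are permuted transitively by the involutions and by reversal of the coorientation. Neither operation changes the total twisting. A circuit can be realized by a loop, which is a single stabilization.
\end{proof}

\subsection{Inside a cap}\label{sub:cap}

Consider the ball of a cap, with a boundary state that contains the compressing slope $r$. A curve of slope $r$ meets the state twice, so it bounds a convex compressing disk with one dividing arc. This disk cuts the ball into two balls with one strand each. We call the structure \emph{standard} if each half is a Darboux ball with a Legendrian diameter. There is exactly one standard structure for each such state.

\begin{lemma}\label{lem:cap}
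\begin{enumerate}
\item A standard cap followed by one of the words in \textup{(C)} is standard.
\item The slab between two nested standard caps is a product of such words.
\item For any structure on $(S^3,K)$, the balls of the caps can be isotoped to standard caps. After a contact isotopy preserving $K$, any two such choices contain a common third one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The attaching arc can be drawn on the side of the compressing curve that contains $a$ and $b$. On the boundary of the corresponding half, the punctures $c,d$ are absent, so the bypass is trivial. Both halves therefore remain standard.

(2) The shortest walk between two edges containing $r$ turns around $r$. In one direction it consists of letters that keep $r$. In the other it takes two steps in each triangle, and every word over it is a product of the words in (C).

In the first case, append words from (C) until the walk returns to its initial edge. By (1), a nonconstant closed walk then carries a standard cap to a standard cap on the same edge. These two caps have the same twisting, contrary to Lemma \ref{lem:twisting}. In the second case, (1) and Lemma \ref{lem:twisting} show that the walk has no extra circuits, as required.

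(3) A \emph{core} of the cap is an unknotted arc joining the two strands and crossing the compressing disk once. A small neighborhood of a Legendrian core is a standard cap, and by uniqueness every standard cap arises in this way.

Two cores are smoothly isotopic. Slide their endpoints together by a contact isotopy along $K$. Then alter one core near its endpoints, winding it around $K$ if necessary, so that the cores agree there and are smoothly isotopic relative to their ends. The argument of Fuchs and Tabachnikov \cite{FT} makes them Legendrian isotopic after stabilization. All alterations and stabilizations take place inside the original caps. A small neighborhood of the common core is the required cap.
\end{proof}

\subsection{The dividing curves on the disks}\label{sub:disks}

Fix a structure on $(S^3,K)$ and remove standard caps. Make the circles $U_v$, $v\in R$, Legendrian, and write $\tb(U_v)=-n_v$. They are unknots, so $n_v\geq1$.

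A \emph{disk system} consists of $d_v$ disjoint convex disks for each ring $v$, one between every two consecutive balls of its piece. Each disk meets $K$ twice and is bounded by a longitudinal ruling curve on a standard neighborhood $N(U_v)$. Removing these neighborhoods and cutting along the disks leaves one slab for each leg.

The dividing set of a disk at $v$ consists of $n_v$ chords. We call the disk \emph{linear} if every outermost chord contains a puncture. For $n_v=1$ this is automatic. For $n_v>1$ it means that the chords are parallel, with one puncture on the first and one on the last. A system is linear if all its disks are.

\begin{lemma}\label{lem:sum}
Suppose that the disks at $v$ are linear, and put $n=n_v$. There are numbers $\mu_1,\dots,\mu_{d_v}\in\frac1n\mathbb{Z}$ with
\begin{equation}\label{eq:sum}
\sum_i\mu_i=w_v+\frac{2-d_v}{n}
\end{equation}
that have the following property. If $n=1$, the state of the $i$-th leg at $v$ has slopes $\{\infty,\mu_i\}$. If $n>1$, then $\mu_i\notin\mathbb{Z}$, and both slopes lie in $[\lfloor\mu_i\rfloor,\lceil\mu_i\rceil]$.
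\end{lemma}

\begin{proof}
Measure angles around the disks in half turns. After an isotopy that may rotate its boundary, each disk has its punctures on the diameter with angles $0$ and $1$. For $n>1$, the chords are perpendicular to this diameter and end at the angles $\pm(j+\frac12)/n$. For $n=1$, the chord is the diameter itself.

Collapse each disk onto its diameter. The sphere between two consecutive disks becomes a flat pillowcase, on which the dividing curve consists of $2n$ parallel segments. Let $\mu_i$ be their slope. It is the number of half turns that the band makes relative to these segments.

Once around the ring, the band makes $w_v$ half turns and the dividing curves of $\partial N(U_v)$ make $-2/n$. Each of the $2d_v$ rounded edges shifts the segments by half their spacing and contributes $-1/(2n)$. This gives \eqref{eq:sum}. The last sign can be checked by taking for the disks the two halves of one convex sphere, where we must have $\mu_1+\mu_2=w_v$.

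The claim for $n=1$ is now clear. For $n>1$, an integral slope would give $n$ dividing curves on the sphere, so $\mu_i\notin\mathbb{Z}$. An arc between consecutive punctures consists of at least one segment, and each of its ends lies at angle $1/(2n)$ from a corner of the pillowcase. Its slope therefore differs from $\mu_i$ by at most $1/n$.
\end{proof}

Using the slopes at $v$, define the \emph{height} $h$ of a state to be $k$ if its slopes are $\{\infty,k\}$, and $k+\frac12$ if both lie in $[k,k+1]$. A letter changes $h$ by at most one, and by at most $\frac12$ if either height is not an integer. Call a state \emph{$v$-far} if $|h|\geq1$.

The map $x\mapsto w-1/x$ preserves the conditions $|x|\geq1$ and $|x|>1$ whenever $|w|\geq2$. Following slopes along a leg with ends $u$ and $v$, we obtain:
\begin{itemize}
\item[$(\dagger)$] A state is not $v$-far if it is $u$-far, or contains the slope $\infty$ of the ring $u$, or contains the compressing slope of the cap $u$.
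\end{itemize}

Let $R'=\{v\in R:n_v>1\}$. For $v\in R'$, a convex level sphere in a leg at $v$ is \emph{$v$-good} if its state contains the slope $\infty$ at $v$. Such a sphere carries a Legendrian circle parallel to $U_v$ with $\tb=-1$. The next lemma is where heaviness enters.

\begin{lemma}\label{lem:good}
Suppose that the disk system is linear and $R'\neq\emptyset$. Then some $v\in R'$ has the following properties.
\begin{enumerate}
\item Every decomposition of the slabs into letters has a $v$-good sphere that is strictly nearer to $v$ than any sphere of the decomposition that is good for the other end of its leg.
\item Delete from one slab the interior of one layer, or of the union of two consecutive layers. Then every decomposition of what remains of the slabs into letters has a $v$-good sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a leg is \emph{blocked at} $v\in R'$ if both its end states are $v$-far. By $(\dagger)$, its other end then lies in $R'$, and the leg is not blocked there. The legs joining elements of $R'$ form a forest, so there are fewer than $|R'|$ of them. Hence we may choose $v\in R'$ at which no leg is blocked.

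Let $h_i$ be the heights of the end states at $v$. By Lemma \ref{lem:sum}, they are not integers, and $|h_i-\mu_i|\leq\frac12-\frac1{n_v}$. Thus
\begin{equation}\label{eq:estimate}
\sum_i\Bigl(|h_i|-\frac12\Bigr)\geq|w_v|-d_v+\frac{d_v-|d_v-2|}{n_v}>2,
\end{equation}
where the last inequality holds because $v$ is heavy. Only the legs with $|h_i|\geq\frac32$ contribute to this sum. They are not blocked, so their other ends have $|h|\leq\frac12$.

Walk along one of these legs away from $v$, and stop at the first sphere with $|h|=1$. It is $v$-good. This sphere and all earlier ones are $v$-far, so $(\dagger)$ gives (1).

Suppose that (2) fails. Then no sphere that remains in a leg at $v$ has integral height, and $h$ is constant on each remaining part of such a leg. Every deleted layer in a leg at $v$ has at least one end among these spheres. The slope common to the two ends of the layer is therefore finite, and states containing the same finite slope differ in height by at most one. So the sum in \eqref{eq:estimate} is at most two, a contradiction.
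\end{proof}

\subsection{Reducing the circles}\label{sub:reduce}

A circle is \emph{parallel} to $U_v$ if the two cobound an annulus that induces the Seifert framing and avoids $K$, the caps and the other circles. We always keep track of the annulus, and use it to identify the new link with $K\cup\U$. A \emph{reduction} replaces one $U_v$ by a parallel Legendrian circle with larger $\tb$.

\begin{lemma}\label{lem:parallel}
For two parallel Legendrian circles $U',U''$, there is a circle which, for each of them, is either a reduction of it or Legendrian isotopic to it in the complement of the rest of the link.
\end{lemma}

\begin{proof}
Make the annulus between them convex. If no dividing arc joined its two boundary components, its core could be realized as an unknot with $\tb=0$. So there are $2j>0$ such arcs. Realize a core $U^*$ that meets each of them once and meets no other arc. Then $\tb(U^*)=-j\geq\tb(U')$. If equality holds, every dividing arc between $U'$ and $U^*$ joins the two circles, and Giroux flexibility foliates this part of the annulus by Legendrian circles. The same argument applies to $U''$.
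\end{proof}

\begin{proposition}\label{prop:confluence}
Every Legendrian realization of $\U$ can be reduced to one with all $n_v=1$. The resulting structure on the complement of the caps, with $K\cup\U$ Legendrian, is independent of the reductions used.
\end{proposition}

\begin{proof}
We follow the pattern of Newman's diamond lemma and use induction on $\sum(n_v-1)$. Assume that this sum is positive. By induction, each reduction has a well-defined final outcome. Call two reductions \emph{equivalent} if their outcomes agree. We must show that a reduction exists and that all reductions are equivalent.

\emph{Step 1: compatible reductions.} Call two reductions \emph{compatible} if their annuli are disjoint, meet only along the original circle, or are nested. Compatible reductions are equivalent. Indeed, if they concern different rings, both can be performed. If they concern the same ring, the new circles are parallel, and Lemma \ref{lem:parallel} applies.

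\emph{Step 2: a system that is not linear.} Some disk has an outermost chord without punctures. A curve that is parallel to the boundary of the punctured disk and avoids this chord gives a reduction. Any two reductions lying on disks of the system are compatible, after one is pushed onto a nearby copy of its disk. The system thus determines one equivalence class of reductions.

\emph{Step 3: a linear system.} Decompose the slabs into letters. Each good sphere gives a reduction, whose annulus runs vertically through the slab to the ring. The reduction from Lemma \ref{lem:good}(1) is compatible with all the others. So the decomposition determines one equivalence class.

This class does not depend on the decomposition. By Theorem \ref{thm:tian}, it suffices to compare two decompositions into layers that agree outside at most two consecutive layers. Refine both into letters, in the same way on their common part. By Lemma \ref{lem:good}(2), they share a good sphere.

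\emph{Step 4: changing the system.} By Theorem \ref{thm:discrete}, it suffices to compare two systems in which a disk $D$ is replaced by a disk $D'$ across one bypass. If neither system is linear, their reductions from Step 2 are compatible.

Suppose that the system containing $D$ is linear. The region between $D$ and $D'$ is a layer at the end of one of its slabs. Lemma \ref{lem:good}(2) gives a good sphere outside this layer, and we choose its annulus outside the layer too. If the second system is linear, this reduction belongs to the classes of both systems. If it is not, this reduction is compatible with a reduction on $D'$. Hence all disk systems determine the same class.

\emph{Step 5: an arbitrary reduction.} Let $U'$ be a reduction of $U_v$. Its annulus is a collar of a smooth disk in the required isotopy class. We can therefore choose a disk system with $U'$ as a Legendrian curve on one of the disks. This disk is not linear, since on a linear disk every curve around both punctures meets all $n_v$ chords twice. So $U'$ belongs to the class of Step 2.
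\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:circles}]
We first build a structure from a decoration. At a ring $v$, take the unknot $U_v$ with $\tb=-1$ in the standard $S^3$, and $d_v$ convex meridian disks of the complement of $N(U_v)$. Put two punctures on the dividing arc of each disk. A neighborhood of $N(U_v)$ and the disks is a tight $S^3$ with $d_v$ balls removed.

Normalize the disks as in Lemma \ref{lem:sum}. The numbers $k_i=\mu_i$ then determine the dividing curves on the annuli between the disks, and \eqref{eq:sum} is the only condition on them. The order of the punctures on one disk determines the coorientation. Hence the end states allowed at a ring in Definition \ref{def:decoration} correspond exactly to the possible contact neighborhoods. Glue these pieces to the slabs given by the words and to standard caps. All gluings are along spheres, so the result is tight.

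The moves (R1)--(R4) and (C) preserve this structure by Proposition \ref{prop:slab} and Lemma \ref{lem:cap}. To interpret (T), consider a bypass on a disk with one dividing arc, and view it on the sphere of the first adjacent leg. The two punctures $*$ lie together in one of the intervals $H,I,J$ from the proof of Proposition \ref{prop:slab}.
\begin{itemize}
\item If they lie in $H$, the only nontrivial bypass is $X$.
\item If they lie in $I$, the nontrivial bypasses are $S$, a forward loop, and $\mv{pq}*$. The last is a product of two words $S$.
\item If they lie in $J$, we get $Z$, a backward loop, or two words $Z$ in the same way.
\end{itemize}
Read from the other side of the disk, these layers are the words in the lower row of the table. So (T) moves a layer from one leg to the next, and every bypass on a disk acts by at most two moves (T).

We have obtained a surjection from decorations modulo moves onto the elements of $\Leg(K\cup\U)$ with all $\tb(U_v)=-1$. Both theorems follow once we invert its composition with the map that forgets $\U$.

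Given a structure on $(S^3,K)$, choose standard caps and Legendrian circles. Reduce the circles, choose a disk system, and write each slab as a word. We check that the resulting class of decorations is independent of these choices.

The words matter only up to (R1)--(R4), by Proposition \ref{prop:slab}. The disks matter only up to (T), by Theorem \ref{thm:discrete} and the list above. The reductions do not matter, by Proposition \ref{prop:confluence}.

For two choices of circles, subdivide a smooth isotopy between them into small steps, each moving one circle. The positions before and after a step are both parallel to a common push-off. After Legendrian approximation, Lemma \ref{lem:parallel} and Proposition \ref{prop:confluence} show that they have the same outcome.

Finally, by Lemma \ref{lem:cap}(3), we need only compare a choice of caps with a smaller one. Keep the circles and disks fixed. Then the words change by moves (C), by Lemma \ref{lem:cap}(2).

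This defines a map from $\Leg(K)$ to decorations modulo moves. Since it only cuts a structure into the pieces used above, it is the required inverse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:transverse}]
Every component of $K$ passes through a slab, where it can be stabilized by inserting a loop. This gives the first claim. The second follows because transverse isotopy classes are the Legendrian isotopy classes modulo negative stabilization \cite{EFM,EH}.
\end{proof}

\subsection{Maximal Thurston--Bennequin representatives}\label{sub:count}

From now on all vertices are heavy, and we take them all as rings. The legs are then the edges of $T$. The \emph{length} of a decoration is its total number of letters. As there are no caps, the moves preserve it. Note that $t_v$ has the same sign as $w_v$.

\begin{proposition}\label{prop:length}
For a fixed orientation of $K$, the number $3\,\tb+\mathrm{length}$ is the same for all decorations. The representatives with maximal $\tb$ are given by the decorations of length
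$$\sum_{w_v>0}t_v+2\sum_{w_v<0}|t_v|-3e_-,$$
where $e_-$ is the number of edges joining two vertices of negative weight.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:twisting}, $3\,\tb+\mathrm{length}$ depends only on the integers $k_i$ at the rings. Append to a leg a loop that ends with $X$, and transfer this letter by (T). Two neighboring integers change by $-1$ and $+1$, while $3\,\tb+\mathrm{length}$ stays the same. So this number is constant.

On an edge $uv$ with integers $j$ at $u$ and $k$ at $v$, the walk runs from $\{0,1/j\}$ to $\{\infty,k\}$. Write $k^-=\max(-k,0)$. The shortest such walk has length $j+3j^-+k+3k^-$, less three if $j$ and $k$ are both negative.

The terms $j$ and $k$ of all edges add up to $\sum t_v$. At a vertex of negative weight, the numbers $k^-$ add up to at least $|t_v|$. A saving of three on an edge at a vertex of positive weight costs at least three in its term $3k^-$. This proves that the displayed number is a lower bound. It is attained by taking all $k_i\geq0$ at the vertices of positive weight and all $k_i<0$ at the others.
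\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
By the preceding computation, a decoration has minimal length exactly when all $k_i\geq0$ and all walks are shortest. The word on an edge $uv$ then consists of letters $X$ for $u$, followed by letters $X$ for $v$. The two parts meet at a state with slopes $\{0,\infty\}$.

Such a word has at most one pair of consecutive letters in a common triangle. The only moves that apply are therefore (R1) within either part and transfers of $X$. These preserve the orientation of the middle state of each edge. They also preserve, for each disk, the total number of letters that exchange its two strands.

We can move all letters belonging to a disk into the leg that follows it. The decoration is then determined by these numbers and by the orientation of one middle state, since the orientations propagate uniquely through the tree. At $v$, the numbers are $d_v$ arbitrary nonnegative integers with sum $w_v+2-d_v$. There are $\binom{w_v+1}{d_v-1}$ choices for them, and two choices of orientation.
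\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:double}]
There is one leg, and each ring has one disk. Near a ring of negative weight, a shortest word consists of blocks $S$ and $Z$ on the two sides of the disk. Among these blocks, (R1) and (R4) say precisely that blocks on different sides commute, and that $SS$ and $ZZ$ may change sides. Together with (T), this identifies a run of $N$ blocks with an element of length $N$ in the monoid
$$\langle S,Z\mid S^2Z=ZS^2,\ Z^2S=SZ^2\rangle.$$
As in \cite{ENV,FV}, such an element is determined by the numbers of letters $S$ in the even and in the odd positions. So there are $M_N=\lfloor(N+2)^2/4\rfloor$ of them.

The only other move affecting a run is (R1) with the letter that precedes it. Read toward the ring, from the cyclic order $d,a,c,b$, it has the form
$$\mv bd\,\mv a{cd}=\mv ac\,\mv{ab}d.$$
It carries a block from one end of the monoid element to the other, and it reverses the orientation of the state where the run begins. We call this a \emph{rotation}. A given preceding letter permits the rotation of exactly one of the types $S,Z$.

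For $m>0$, a shortest word consists of three blocks followed by $m+1$ letters $X$. These letters can change sides freely by (R1) and (T), so every rotation is permitted. Since three is odd, the rotations identify the two orientations and all elements with the same number of letters $S$. There are four classes.

For $m<0$, a shortest word consists of two blocks, one middle letter, and $N=|m|-2$ further blocks. The data are two monoid elements and the orientations on the two sides of the middle letter. A rotation on one side moves the middle letter to the opposite arc, and so switches the type permitted on the other side. Each choice of data has at most one neighbor from each side, so the equivalence classes are paths and cycles.

Let $z_N$ be the number of elements of length $N$ that can neither begin nor end with $S$. If $N$ is even, the only one is $Z^N$. If $N$ is odd, they are the elements $Z(SZ)^iZ^{2j}$, and $z_N=(N+1)/2$. The same count holds with $S$ and $Z$ exchanged. Counting ends, we find that the number of paths is
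$$\tfrac12(4z_2M_N+4z_NM_2)=2M_N+8z_N.$$

Along a cycle, each element is rotated by $S$ and $Z$ alternately. For odd $N$ this is impossible: in the infinite dihedral quotient it would produce conjugates of a reflection with unbounded length. For even $N$, the data in which both elements contain both letters form cycles of length four, and there are no other cycles. Their number is $(M_2-2)(M_N-2)=2M_N-4$.

The totals are $4M_N+4=m^2+4$ for even $m$, and $2M_N+4(N+1)=\frac12(|m|-1)(|m|+9)$ for odd $m$.
\end{proof}

\end{document}
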